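\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\e{\varepsilon}

\title{Concentration on the light cone and modular theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the vacuum modular Hamiltonian of the free scalar field, to leading order at high frequency, for every bounded convex region $B\subset\RR^d$, $d\geq2$, and every mass. It has a principal symbol $\beta_B(x,p)$, which does not depend on the mass and is the value of a concentration problem for band limited functions on the light cone. The entropy in $B$ of a wave packet is asymptotic to the integral of $\beta_B$. For this field and these regions, this proves the existence and universality of the local temperatures proposed by Arias, Blanco, Casini and Huerta. The symbol is concave in $x$, satisfies a Brunn--Minkowski inequality in $B$, and is isotropic in $p$ only if $B$ is a ball. The same method gives the distribution, on the exponential scale, of the eigenvalues of Slepian's concentration operator for any two bounded convex sets.
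\end{abstract}

\section{Introduction}
In this paper we compute the leading term of the modular Hamiltonian of a region that has no symmetry. The answer comes from an extremal problem of the kind met in signal transmission. We first recall where the question arises.
\smallskip

\noindent{\it The entropy of a wave packet.}
A real solution $\Phi$ of the Klein--Gordon equation of mass $m\geq0$ on $\RR^{1+d}$ is a vector of the one-particle Hilbert space. The solutions with Cauchy data supported in a region $B\subset\RR^d$ span a standard subspace $H(B)$, with modular operator $\Delta_B$. The {\it modular Hamiltonian} $K_B=-\log\Delta_B$ determines the entropy $S_B(\Phi)$ of $\Phi$ in $B$. This is the relative entropy, on the local von Neumann algebra, between the coherent state of $\Phi$ and the vacuum \cite{CLR}.

Let $T_{00}$ be the energy density at time zero. For the half-space $x_1>0$ one has $S(\Phi)=2\pi\int_{x_1>0}x_1T_{00}\,dx$ \cite{BW,CLR}. For the unit ball and $m=0$,
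\begin{equation}\label{ball}
S_B(\Phi)=\pi\int_B(1-|x|^2)\,T_{00}\,dx+\pi\,\frac{d-1}2\int_B\Phi^2\,dx
\end{equation}
\cite{HL,LM}. Starting from \eqref{ball}, Longo \cite{L23} interpreted the prolate operator of Slepian and Pollak \cite{SP} as an entropy operator. He thereby related entropy to the problem of concentrating a function together with its Fourier transform.

Both formulas come from a flow of spacetime symmetries that preserves the region. Much less is known in the absence of such a flow. The massive ball has been studied numerically \cite{BCM}, and the massive interval in $1+1$ dimensions is the subject of \cite{AF}. For regions of general shape, the rigorous results we know are comparisons with wedges and balls \cite{Fr,HLM,CMS}. These do not determine the leading term.
\smallskip

\noindent{\it Local temperatures.}
There is a long-standing expectation that $K_B$ is pseudodifferential in some sense, see \cite{SW}. Arias, Blanco, Casini and Huerta \cite{ABCH} gave it a physical form. Consider an excitation localized near $x\in B$, with very large momentum in the direction $e$. The ratio of its entropy to its energy should have a limit $\beta(x,e)$, a local inverse temperature, and this limit should be independent of the mass. In \cite{ACHP}, a formal WKB argument reduces the computation of $\beta$ for free fields to a complex eikonal equation. That equation is solved there for a slab, and the result depends on $e$. To our knowledge, the existence of the limit has not been proved for any bounded region other than a ball.
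\smallskip

\noindent{\it Concentration on the light cone.}
Let $B$ be bounded, open and convex. Let $F(\tau,p)$ be the Fourier transform of a test function supported in the causal completion of $B$, and let
\[
F_\pm(p)=F(\pm|p|,p)
\]
be its restrictions to the two halves of the light cone. We say that $F$ {\it peaks at} $(x,p)$, where $p\neq0$, if $|F_+|$ takes a non-zero maximum at $p$ and $\nabla\log F_+(p)=-ix$. Thus $p$ is the dominant frequency of the signal, and $x$ is the position at which that frequency is found.

Such an $F$ cannot vanish on the lower cone, and we ask how small it can be there. Put
\begin{equation}\label{gamma}
\Gamma(F)=2\log\frac{\max|F_+|}{\max|F_-|}\,,\qquad
\gamma_B(x,p)=\sup\{\Gamma(F):F\text{ peaks at }(x,p)\}\,,
\end{equation}
\begin{equation}\label{beta}
\beta_B(x,p)=\lim_{r\to\infty}\frac{\gamma_B(x,rp)}r\,.
\end{equation}
The mass does not enter these definitions.

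Our main result, Theorem \ref{main}, is that {\it $\beta_B$ is the principal symbol of $K_B$, for every mass}. Consider a wave packet located at $x$, with momentum $\xi/h$. As $h\to0$, its spectral measure for $hK_B$ concentrates at the value $\beta_B(x,\xi)$, up to an error smaller than every power of $h$. It follows that
\[
h\,S_B(\Phi_h)\longrightarrow\int_{B\times\RR^d}\beta_B\,d\mu
\]
for wave packets $\Phi_h$ with limit phase space distribution $\mu$ (Theorem \ref{entropy}). So the local temperatures exist and do not depend on the mass.
\smallskip

\noindent{\it The shape of the region.}
The functions $F$ can be multiplied, and this gives a Brunn--Minkowski inequality,
\[
\beta_{B+B'}(x+x',p)\geq\beta_B(x,p)+\beta_{B'}(x',p)\,.
\]
In particular, the inverse temperature is a concave function of the position. We also obtain a converse to \eqref{ball}: the entropy is asymptotically a weighted integral of the energy density only if $B$ is a ball (Theorem \ref{rigid}). In Sect.~\ref{slepian} we apply the method to the concentration problem in $\RR^d$, where it takes the place of the prolate operator.

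The use of products to obtain a concave limit is familiar from the theory of filtered linear series \cite{BC}. The logarithm of the ratio of two Hilbert norms on holomorphic sections has been studied on compact K\"ahler manifolds by Berndtsson \cite{Be} and Finski \cite{Fi}. These works are the model for our point of view, but we use none of their results.

Our statements concern the leading order only. We do not describe the modular flow at finite times, and convexity is used in an essential way.

\section{The modular operator as a concentration operator}
Throughout, $d\geq2$, $m\geq0$ and $\omega=(|p|^2+m^2)^{1/2}$. The set $B\subset\RR^d$ is non-empty, bounded, open and convex. We write $B_\e$ for its open $\e$-neighbourhood, and put
\[
\delta(x)={\rm dist}(x,\RR^d\setminus B)\,,\qquad \sigma_B(e)=\sup_{y\in B}y\cdot e\,.
\]
The function $\delta$ is concave on $B$.

The one-particle space is $L^2(\RR^d,dp)$. The wave packet with real Cauchy data $f,g$ is the vector
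\[
\Phi=(2\omega)^{-1/2}(\hat g-i\omega\hat f)\,,
\]
with the unitary Fourier transform. Then $(\Phi,\omega\Phi)=\int T_{00}\,dx$. The closure $H(B)$ of the vectors with $f,g\in C_0^\infty(B)$ is a standard subspace \cite{Ar}. Its Tomita operator is $S(\Phi_1+i\Phi_2)=\Phi_1-i\Phi_2$, for $\Phi_1,\Phi_2\in H(B)$. We set
\[
\Delta_B=S^*S\,,\qquad K_B=-\log\Delta_B\,,\qquad \Pi_E=\chi_{[E,\infty)}(K_B)\,.
\]

The causal completion of $B$ is the convex open set $O_B=\{(t,y):|t|<\delta(y)\}$. Let $\E(B)$ be the space of entire functions
\[
F(\tau,p)=\int w(t,y)\,e^{i(\tau t-p\cdot y)}\,dt\,dy\,,\qquad w\in C_0^\infty(O_B)\ \text{complex}.
\]
We call $w$ the {\it source} of $F$. The restrictions of $F$ to the two mass shells define the vectors
\[
[F]_\pm(p)=(2\omega)^{-1/2}F(\pm\omega,p)\,.
\]
By the finite speed of propagation,
\begin{equation}\label{cauchy}
F(\pm\omega,p)=A_0(p)\pm\omega A_1(p)\,,
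\end{equation}
where $A_0,A_1$ are Fourier transforms of functions in $C_0^\infty(B)$. The vectors $[F]_+$ with real source are dense in $H(B)$.

The next lemma says that large modular energy means strong concentration on the upper mass shell.

\begin{lemma}\label{conc}
Let $E\in\RR$.

$(a)$ For $F\in\E(B)$ we have $\|(1-\Pi_E)[F]_+\|\leq e^{E/2}\|[F]_-\|$.

$(b)$ For every vector $\psi$ there is $F\in\E(B)$ with
\[
\|[F]_+\|\leq1\,,\qquad\|[F]_-\|\leq e^{-E/2}\,,\qquad|(\psi,[F]_+)|\geq\tfrac12\|\Pi_E\psi\|\,.
\]
\end{lemma}
\begin{proof}
The operator $S$ acts by conjugating the source, so $(S[F]_+)(p)=\overline{[F]_-(-p)}$. Hence
\[
\|\Delta_B^{1/2}[F]_+\|=\|[F]_-\|\,.
\]
Since $\Delta_B\geq e^{-E}$ on the range of $1-\Pi_E$, this gives $(a)$.

The squared graph norm of $\Phi_1+i\Phi_2$ is $2\|\Phi_1\|^2+2\|\Phi_2\|^2$, so the vectors $[F]_+$ form a core for $\Delta_B^{1/2}$. If $\Pi_E\psi\neq0$, we obtain $(b)$ by approximating $\frac34\Pi_E\psi/\|\Pi_E\psi\|$ in the graph norm. Otherwise take $F=0$.
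\end{proof}

\section{The extremal problem}
We now study the quantities \eqref{gamma} and \eqref{beta}, for $F\in\E(B)$, $x\in\RR^d$ and $p\neq0$.

Let $\G=\RR_+\times SO(d)$. An element $g=(\lambda,R)$ acts on $\RR^d$ as the matrix $\lambda R$, and on $\RR^{1+d}$ by $g(\tau,p)=(\lambda\tau,\lambda Rp)$. It preserves both halves of the light cone and acts transitively on each of them, the vertex excepted.

\begin{lemma}\label{ops}
Let $F\in\E(B)$ peak at $(x,p)$.

$(a)$ For $g\in\G$, the function $F\circ g\in\E(g^TB)$ peaks at $(g^Tx,g^{-1}p)$. For $y\in\RR^d$, the product of $F$ with the plane wave $q\mapsto e^{-iy\cdot q}$ belongs to $\E(B+y)$ and peaks at $(x+y,p)$. Neither operation changes $\Gamma$.

$(b)$ Every point close enough to $(x,p)$ is the peak of a function in $\E(B)$ with the same value of $\Gamma$.

$(c)$ If $F'\in\E(B')$ peaks at $(x',p)$, then $FF'\in\E(B+B')$ peaks at $(x+x',p)$, and $\Gamma(FF')\geq\Gamma(F)+\Gamma(F')$.
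\end{lemma}
\begin{proof}
Part $(a)$ is a change of variables. Part $(b)$ follows from $(a)$, because the source has compact support in the open set $O_B$. For $(c)$, the source of $FF'$ is the convolution of the sources, and $O_B+O_{B'}\subset O_{B+B'}$.
\end{proof}

\begin{lemma}\label{finite}
For all $x\in\RR^d$, $p\neq0$ and every unit vector $e$,
\[
-\infty<\gamma_B(x,p)\leq2\pi|p|\big(\sigma_B(e)-x\cdot e\big)\,.
\]
\end{lemma}
\begin{proof}
Let $F$ peak at $(x,p)$, with $\max|F_+|=1$. Let $(\tau(s),q(s))$ be the image of $(|p|,p)$ under the boost along $e$ with complex rapidity $s$, and put
\[
\varphi(s)=F(\tau(s),q(s))\,e^{i\sigma_B(e)\,q(s)\cdot e}\,.
\]
In the strip $0\leq\Im s\leq\pi$ we have $\Im q\cdot e\geq|\Im\tau|$, while the components of $q$ orthogonal to $e$ remain real. On $O_B$ we have $\sigma_B(e)-y\cdot e\geq|t|$. Hence $\varphi$ is bounded in the strip.

The lower edge of the strip is mapped into the upper cone, and the upper edge into the lower cone. By the three lines theorem, $|\varphi(i\theta)|\leq e^{-\theta\Gamma(F)/2\pi}$ for $0\leq\theta\leq\pi$. On the other hand,
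\[
|\varphi(0)|=1\,,\qquad(\log\varphi)'(0)=i|p|\big(\sigma_B(e)-x\cdot e\big)\,.
\]
Letting $\theta\to0$ gives the upper bound.

For the lower bound we must find some $F$ that peaks at $(x,p)$. Fix an open ball $U$ with closure in $O_B$. Consider the functions with source in $C_0^\infty(U)$, together with the Schwartz functions that vanish near the closed upper cone. They span a dense subspace of the Schwartz space. Indeed, a tempered distribution annihilating them is supported in the upper cone and its Fourier transform vanishes on $U$, so it is zero by the edge of the wedge theorem.

We can therefore choose $F$, with source in $U$, such that $F_+(q)$ approximates $e^{-ix\cdot q-|q-p|^2}$ uniformly on $\RR^d$, and in $C^1$ near $p$. Then $F$ peaks at a point as close to $(x,p)$ as we wish. We move the peak to $(x,p)$ by Lemma \ref{ops}$(a)$, and the source remains in $O_B$.
\end{proof}

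\begin{proposition}\label{props}
The limit \eqref{beta} exists and equals $\sup_{r>0}\gamma_B(x,rp)/r$. The function $\beta_B$ is finite and continuous on $\RR^d\times(\RR^d\setminus0)$, positively homogeneous of degree one in $p$, and concave in $x$. It increases with $B$, and $\beta_{B_\e}\to\beta_B$ pointwise as $\e\to0$. Moreover,
\begin{equation}\label{BM}
\beta_{B+B'}(x+x',p)\geq\beta_B(x,p)+\beta_{B'}(x',p)\,,
\end{equation}
\begin{equation}\label{wedge}
\beta_B(x,p)\leq2\pi|p|\big(\sigma_B(e)-x\cdot e\big)\,,\qquad|e|=1\,.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{ops}$(a)$, we have $\gamma_B(x,rp)=\gamma_{rB}(rx,p)$. Convexity gives $rB+r'B=(r+r')B$, so $r\mapsto\gamma_B(x,rp)$ is superadditive by Lemma \ref{ops}$(c)$. This function is finite by Lemma \ref{finite} and lower semicontinuous by Lemma \ref{ops}$(b)$. It is therefore locally bounded below, and Fekete's lemma gives the first assertion.

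Homogeneity, monotonicity, \eqref{BM} and \eqref{wedge} now follow from the two lemmas. So does the scaling law
\[
\beta_{\lambda B}(\lambda x,p)=\lambda\beta_B(x,p)\,.
\]
Together with \eqref{BM}, it shows that $\beta_B$ is concave in $x$, hence continuous in $x$.

Translate $B$ so that $0\in B$. Then $B_\e\subset(1+C\e)B$, and the scaling law gives $\beta_{B_\e}\to\beta_B$.

As a supremum of lower semicontinuous functions, $\beta_B$ is lower semicontinuous. If $R$ is a rotation close enough to the identity, then
\[
\beta_B(x,R^{-1}p)=\beta_{RB}(Rx,p)\leq\beta_{B_\e}(Rx,p)\,.
\]
With homogeneity and the continuity in $x$, this gives upper semicontinuity.
\end{proof}

\section{The symbol of the modular Hamiltonian}
Fix a real $\chi\in C_0^\infty(\RR^d)$ with $\|\chi\|=1$. For small $h>0$ and $z=(x,\xi)$, put
\[
\psi_z(p)=h^{d/4}\chi(u)\,e^{-ix\cdot p}\,,\qquad u=h^{1/2}(p-\xi/h)\,.
\]
This is a unit vector located at $x$, with momentum $\xi/h$. We have the resolution of the identity
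\begin{equation}\label{res}
(2\pi h)^{-d}\int|\psi_z\rangle\langle\psi_z|\,dz=1\,.
\end{equation}
The letter $C$ denotes constants independent of $h$. We write $O(h^\infty)$ for a quantity that is $O(h^N)$ for every $N$.

We call a function of $p$ {\it regular} if, as a function of $u$, it is bounded together with each of its derivatives near ${\rm supp}\,\chi$, uniformly in $h$. Suppose that $\varphi$ is uniformly smooth near $\xi$, with $\Re\varphi(\xi)=O(h)$ and $\nabla\varphi(\xi)=O(h)$. By Taylor's formula,
\begin{equation}\label{reg}
\exp\big(\pm h^{-1}\varphi(hp)\big)\quad\text{is regular.}
\end{equation}

\subsection{The lower bound}
\begin{proposition}\label{lower}
Let $\beta_B(z_0)>E$. Then $\|(1-\Pi_{E/h})\psi_z\|=O(h^\infty)$, uniformly for $z$ in a neighbourhood of $z_0$.
\end{proposition}
\begin{proof}
Write $z_0=(x_0,\xi_0)$. Choose $r>0$ and $F\in\E(B)$ peaking at $(x_0,r\xi_0)$, with $\max|F_+|=1$ and $\Gamma=\Gamma(F)>rE$. This function is fixed throughout the proof.

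Let $n$ be the integer part of $1/rh$. The function $F(\,\cdot\,/n)^n$ peaks at $(x_0,nr\xi_0)$. Its source is supported in the convex hull of the support of the source of $F$, which is a compact subset of $O_B$.

Let $z=(x,\xi)$ be near $z_0$. By Lemma \ref{ops}$(a)$, we can choose $g\in\G$ near the identity and a small $y\in\RR^d$ such that
\[
G(\tau,p)=e^{-iy\cdot p}\,F\big(g(\tau,p)/n\big)^n
\]
peaks at $(x,\xi/h)$. The source of $G$ remains in a fixed compact subset of $O_B$.

We now pass from the cone to the mass shell. Replacing $|p|$ by $\omega$ moves the argument of $F$ by at most $Cm/n$, and $F$ has bounded gradient. Hence, for all $p$,
\begin{equation}\label{Gb}
|G(\omega,p)|\leq(1+C/n)^n\leq C\,,\qquad|G(-\omega,p)|\leq(e^{-\Gamma/2}+C/n)^n\leq Ce^{-\Gamma/2rh}\,.
\end{equation}
For $hp$ near $\xi$ we can write $e^{ix\cdot p}G(\omega,p)=\exp(h^{-1}\varphi(hp))$, with $\varphi$ uniformly smooth. If $m=0$, the peak condition says that $\Re\varphi(\xi)=0$ and $\nabla\varphi(\xi)=0$. A positive mass changes $\varphi$ by $O(h^2)$ in every $C^k$ norm. So \eqref{reg} applies, and
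\[
M(p)=\frac{(2\omega)^{1/2}\psi_z(p)}{G(\omega,p)}
\]
is a fixed power of $h$ times $\chi(u)$ times a regular function.

The inverse Fourier transform of $M$ therefore decays rapidly on the scale $h^{1/2}$ around the origin. Cutting it off smoothly to a small fixed ball, we obtain an entire function $M_1$ with
\[
M_1G\in\E(B)\,,\qquad M-M_1=O(h^\infty)\ \text{ in }L^2\cap L^\infty\,.
\]
Since $1/\omega$ is locally integrable, \eqref{Gb} gives
\[
[M_1G]_+=\psi_z+O(h^\infty)\,,\qquad\|[M_1G]_-\|\leq h^{-C}e^{-\Gamma/2rh}\,.
\]
As $\Gamma/r>E$, the proposition follows from Lemma \ref{conc}$(a)$.
\end{proof}

\subsection{Removing the mass}
For the opposite bound we must go from the mass shell to the cone, and an error that is merely exponentially small would be too large. The next lemma makes this passage with a smaller error.

\begin{lemma}\label{mass}
Fix $\e>0$, $L>0$ and a compact set of vectors $\xi\neq0$. For small $h$ and $\xi$ in this set there is a function $a$ on $\RR$ with the following properties.

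$(a)$ $0\leq a\leq1$, and $1/a(|p|)$ is regular.

$(b)$ For every $F\in\E(B)$ there is an entire function $G$, whose source is a distribution with compact support in $O_{B_\e}$, such that
\[
\big\|(2\omega)^{-1/2}G_\pm-a(|p|)[F]_\pm\big\|\leq e^{-L/h}\big(\|[F]_+\|+\|[F]_-\|\big)\,.
\]
\end{lemma}
\begin{proof}
If $m=0$, take $a=1$ and $G=F$. Let $m>0$. Put $\kappa=\pi h/2|\xi|$, and let $n$ be the integer part of $\e/2\kappa$. The odd polynomial
\[
P(\tau)=\sum_{j=0}^n\binom{1/2}{j}m^{2j}\tau^{2n+1-2j}
\]
satisfies
\begin{equation}\label{P}
\big|P(\tau)-\tau^{2n}(\tau^2+m^2)^{1/2}\big|\leq4m^{2n+1}\,,\qquad\tau\geq0\,.
\end{equation}
For $\tau\geq m$, this is the bound for the remainder of an alternating series. For $\tau\leq m$, we estimate the two terms separately, using $\sum_j|\binom{1/2}j|=2$.

Define
\[
a(\tau)=\sin^{2n}(\kappa\tau)\,,\qquad b(\tau)=P(\tau)\Big(\frac{\sin\kappa\tau}\tau\Big)^{2n}\,.
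\]
The function $a$ has a maximum equal to $1$ at $|\xi|/h$, and $n=O(1/h)$. So $(a)$ follows from \eqref{reg}.

Both $a$ and $b$ are entire of exponential type at most $\e$, and polynomially bounded on $\RR$. With $A_0,A_1$ as in \eqref{cauchy}, put
\[
G(\tau,p)=a(\tau)A_0(p)+b(\tau)A_1(p)\,.
\]
By the Paley--Wiener theorem, the source of $G$ has compact support in $[-\e,\e]\times B$, hence in $O_{B_\e}$. Since $a$ is even and $b$ is odd,
\[
G_\pm(p)-a(|p|)F(\pm\omega,p)=\pm\big(b(|p|)-\omega\,a(|p|)\big)A_1(p)\,.
\]
By \eqref{P}, the bracket is bounded by $4m(\kappa m)^{2n}$. Also $(2\omega)^{1/2}A_1=[F]_+-[F]_-$ and $\omega\geq m$. So the norm in $(b)$ is at most
\[
2(\kappa m)^{2n}\,\big\|[F]_+-[F]_-\big\|\,.
\]
Finally, $(\kappa m)^{2n}\leq\exp\big(-c\,h^{-1}\log h^{-1}\big)$ for some $c>0$.
\end{proof}

\subsection{The upper bound}
\begin{proposition}\label{upper}
Suppose that $\|\Pi_{E/h}\psi_z\|\geq h^N$ for a fixed $N$, along a sequence with $h\to0$ and $z\to z_0=(x_0,\xi_0)$, $\xi_0\neq0$. Then $\beta_B(z_0)\geq E$.
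\end{proposition}
\begin{proof}
Fix $\e>0$ and write $z=(x,\xi)$. We shall construct a competitor for the extremal problem of $B_{2\e}$.

Apply Lemma \ref{conc}$(b)$ to $\psi_z$ and $E/h$. Then apply Lemma \ref{mass}, with $L>|E|$, to the resulting function. Put $U=e^{ix\cdot p}G$. The source of $U$ lies in $O_{B_\e-x}$, and
\begin{equation}\label{U1}
\|\omega^{-1/2}U_+\|\leq C\,,\qquad\|\omega^{-1/2}U_-\|\leq Ce^{-E/2h}\,,
\end{equation}
\begin{equation}\label{U2}
\Big|\int\chi_1(u)\,U_+(p)\,dp\Big|\geq h^C\,.
\end{equation}
Here $\chi_1=\chi\cdot(h\omega)^{-1/2}/a$, which is bounded in $C_0^\infty$ as a function of $u$.

\smallskip\noindent{\it Localization in position.}
The map $g\mapsto g\xi$ is a submersion of $\G$ onto $\RR^d\setminus0$. In coordinates adapted to it, multiply $\chi_1$ by a bump function of width $h^{1/2}$ along the fibres, and normalize. This gives $\theta\in C_0^\infty(\G)$, supported within distance $Ch^{1/2}$ of the identity, such that
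\[
\int_\G\theta(g)\,v(g\xi/h)\,dg=\int\chi_1(u)\,v(p)\,dp
\]
for every continuous $v$. The derivatives of $\theta$ of order $j$ are bounded by $C_jh^{-C-j/2}$, with $C$ independent of $j$. Put
\[
V=\int_\G\theta(g)\;U\circ g\;dg\,.
\]
By \eqref{U2}, we have $|V_+(\xi/h)|\geq h^C$. For every $p\neq0$, transitivity and the Schwarz inequality give
\begin{equation}\label{V}
|V_\pm(p)|\leq h^{-C}|p|^{-d/2}(1+|p|)^{1/2}\,\|\omega^{-1/2}U_\pm\|\,.
\end{equation}
Derivatives of $V$ along the action of $\G$ can be transferred to $\theta$. Therefore
\begin{equation}\label{dV}
|\partial^\alpha V_+(p)|\leq C_\alpha h^{-C+|\alpha|/2}\qquad\text{for }|hp-\xi|\leq|\xi|/2\,,
\end{equation}
with $C$ independent of $\alpha$.

\smallskip\noindent{\it Localization in frequency.}
Let $\varrho$ be the Fourier transform of a function in $C_0^\infty(\RR^{1+d})$, with $\varrho(0)=1$. Define
\[
Z(\tau,p)=(h\tau)^d\,\varrho\big(h^{1/2}(\tau-|\xi|/h),\,h^{1/2}(p-\xi/h)\big)\,V(\tau,p)\,.
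\]
The last two operations enlarge the support of the source by $O(h^{1/2})$, and the second one makes the source smooth. So $Z\in\E(B_{2\e}-x)$ for small $h$.

The factor $\tau^d$ removes the singularity of \eqref{V} at $p=0$. By \eqref{U1} and \eqref{V},
\begin{equation}\label{Z}
\max|Z_-|\leq h^{-C}e^{-E/2h}\,,\qquad M:=\max|Z_+|\geq h^C\,.
\end{equation}
Moreover, $Z_+=O(h^\infty)$ on the set $|p-\xi/h|\geq h^{-3/4}$. Hence the maximum $M$ is attained at a point $p_*$ with $hp_*\to\xi_0$. So $Z$ peaks at $(y,p_*)$ for some $y\in\RR^d$, and $|y|=|\nabla Z_+(p_*)|/M$.

\smallskip\noindent{\it The position of the peak.}
Consider $Z_+/M$ as a function of $h^{1/2}(p-p_*)$ on the unit ball. It is bounded by $1$. By \eqref{dV} and \eqref{Z}, its derivatives of order $j$ are bounded by $C_jh^{-C}$, with $C$ independent of $j$. By the Landau--Kolmogorov interpolation inequality, its gradient is bounded by $C_j'h^{-C/j}$. Taking $j$ large, we get $|y|\leq h^{1/4}$ for small $h$.

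We now translate back by $x$. Since $\beta\geq\gamma$ and $\beta$ is homogeneous, \eqref{Z} gives
\[
\beta_{B_{2\e}}(x+y,hp_*)\geq h\,\Gamma(Z)\geq E-Ch\log h^{-1}\,.
\]
Let $h\to0$ and then $\e\to0$. Proposition \ref{props} yields $\beta_B(z_0)\geq E$.
\end{proof}

By compactness, Propositions \ref{lower} and \ref{upper} give our main result.

\begin{theorem}\label{main}
Let $B\subset\RR^d$, $d\geq2$, be bounded, open and convex, and let $m\geq0$. For every $E\in\RR$, as $h\to0$,
\[
\big\|\chi_{(-\infty,E)}(hK_B)\,\psi_z\big\|=O(h^\infty)\qquad\text{if }\beta_B(z)>E\,,
\]
\[
\big\|\chi_{[E,\infty)}(hK_B)\,\psi_z\big\|=O(h^\infty)\qquad\text{if }\beta_B(z)<E\,.
\]
The estimates are uniform on compact subsets of the corresponding open sets of $\RR^d\times(\RR^d\setminus0)$.
\end{theorem}

The point $x$ need not belong to $B$. Outside $\bar B$ the symbol is negative, by \eqref{wedge}.

Let $\mu$ be a finite measure on $\RR^d\times(\RR^d\setminus0)$. We say that the vectors $\Phi_h$ have {\it limit distribution} $\mu$ if
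\[
(2\pi h)^{-d}\,|(\psi_z,\Phi_h)|^2\,dz\longrightarrow\mu
\]
against bounded continuous functions. By \eqref{res}, $\|\Phi_h\|^2$ then tends to the total mass of $\mu$.

\begin{corollary}\label{spectral}
If $\Phi_h$ has limit distribution $\mu$, then for every bounded continuous $\varphi$,
\[
\big(\Phi_h,\varphi(hK_B)\Phi_h\big)\longrightarrow\int\varphi(\beta_B)\,d\mu\,.
\]
\end{corollary}
\begin{proof}
Let $0\leq c\leq1$ be continuous, with compact support in $\{\beta_B>E\}$, and put
\[
A=(2\pi h)^{-d}\int c(z)\,|\psi_z\rangle\langle\psi_z|\,dz\,.
\]
Then $0\leq A\leq1$, and $\|(1-\Pi_{E/h})A\|\to0$ by Theorem \ref{main}. Hence $(\Phi_h,A\Phi_h)\leq\|\Pi_{E/h}\Phi_h\|^2+o(1)$. Letting $c$ increase, we get
\[
\liminf\|\Pi_{E/h}\Phi_h\|^2\geq\mu\{\beta_B>E\}\,.
\]
In the same way, $\liminf\|(1-\Pi_{E/h})\Phi_h\|^2\geq\mu\{\beta_B<E\}$. The total masses converge, so the distribution functions converge at every point of continuity of the limit.
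\end{proof}

\section{Entropy and local temperature}
We use the following properties of the entropy of a vector \cite{CLR}. The functional $S_B$ is a non-negative real quadratic form, and it increases with $B$. It vanishes on wave packets whose Cauchy data vanish on $B$. If $\Phi\in H(B)$, then $S_B(\Phi)=(\Phi,K_B\Phi)$.

\begin{theorem}\label{entropy}
Let $\Phi_h$ be wave packets of mass $m\geq0$, with smooth Cauchy data supported in a fixed ball. Suppose that $\|\omega\Phi_h\|=O(1/h)$ and that $\Phi_h$ has limit distribution $\mu$. Then, for every bounded open convex set $B$,
\[
\lim_{h\to0}h\,S_B(\Phi_h)=\int_{B\times\RR^d}\beta_B\,d\mu\,.
\]
\end{theorem}
\begin{proof}
For data supported in a fixed ball and $d\geq2$, the norm $\|\Phi\|$ is equivalent to the norm of $(f,g)$ in $H^{1/2}\oplus H^{-1/2}$. Likewise, $\|\Phi\|+\|\omega\Phi\|$ is equivalent to the norm in $H^{3/2}\oplus H^{1/2}$. The hypothesis on $\omega\Phi_h$ implies that $\int|\xi|\,d\mu<\infty$.

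Suppose first that the data are supported in $B$. Then $\mu$ is carried by $\bar B\times\RR^d$, and $S_B(\Phi_h)=(\Phi_h,K_B\Phi_h)$. In view of Corollary \ref{spectral}, we only have to control the tails of the spectral measure.

The negative part of $K_B$ is at most $\Delta_B$, and $\|\Delta_B^{1/2}\Phi_h\|=\|\Phi_h\|$. So its contribution to $hS_B(\Phi_h)$ is $O(h)$.

For the positive part, let $W\supset B$ be a half-space. The Tomita operator of $W$ extends that of $B$, so
\[
(1+e^s\Delta_B)^{-1}\leq(1+e^s\Delta_W)^{-1}\,,\qquad s\in\RR\,.
\]
Integrating over $s\geq L/h$, we get
\[
\big(\Phi_h,\log(1+e^{K_B-L/h})\Phi_h\big)\leq\big(\Phi_h,\log(1+e^{K_W-L/h})\Phi_h\big)\,.
\]
By \cite{BW}, $K_W$ is $2\pi$ times a boost generator. On Cauchy data this generator is a differential operator with affine coefficients, and $\|K_W\Phi_h\|=O(1/h)$. Therefore, for $L>0$,
\[
\big(\Phi_h,(hK_B-L)_+\Phi_h\big)\leq\frac{\|hK_W\Phi_h\|^2}L+h\log2\,\|\Phi_h\|^2\leq\frac CL+Ch\,.
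\]
It follows that $hS_B(\Phi_h)\to\int\max(\beta_B,0)\,d\mu$. This is the stated limit, because $\beta_B$ is positive in $B$ and vanishes on $\partial B$. Indeed, if $x\in B$, take $F=e^{-ix\cdot q}\varrho(\tau-|p|,q-p)$, where $\varrho$ is the transform of an even, non-negative bump function with small support. It peaks at $(x,p)$ and $\Gamma(F)>0$. The vanishing on $\partial B$ then follows from continuity and \eqref{wedge}.

In the general case, fix $\e>0$. Choose smooth functions $0\leq\phi_0,\phi_1\leq1$ with $\phi_0+\phi_1=1$ on $B$, such that $\phi_0\in C_0^\infty(B)$ and $\phi_1$ is supported within distance $\e$ of $\partial B$. Let $\phi_j\Phi_h$ be the wave packet obtained by multiplying the Cauchy data by $\phi_j$. The operators $\omega^{\pm1/2}\phi_j\,\omega^{\mp1/2}$ are bounded and differ from $\phi_j$ by terms of lower order. Since $\mu$ does not charge $\xi=0$, the packets $\phi_j\Phi_h$ have limit distribution $\phi_j^2\mu$. They also satisfy the other hypotheses of the theorem. Now
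\[
\big|S_B(\Phi_h)^{1/2}-S_B(\phi_0\Phi_h)^{1/2}\big|\leq S_B(\phi_1\Phi_h)^{1/2}\leq S_{B_{2\e}}(\phi_1\Phi_h)^{1/2}\,.
\]
By the first case, $hS_B(\phi_0\Phi_h)\to\int\beta_B\,\phi_0^2\,d\mu$. By the first case and \eqref{wedge}, the limit of $hS_{B_{2\e}}(\phi_1\Phi_h)$ is at most $6\pi\e\int|\xi|\,d\mu$. We conclude by letting $\e\to0$.
\end{proof}

As an example, let $e$ be a unit vector and let $v\in C_0^\infty(\RR^d)$ be real and non-zero. The Cauchy data
\[
f=v\cos(e\cdot x/h)\,,\qquad g=h^{-1}v\sin(e\cdot x/h)
\]
describe a beam that travels in the direction $e$. After normalization, its limit distribution is $v^2dx\otimes\delta_e$. Hence
\begin{equation}\label{beam}
\frac{S_B(\Phi_h)}{\int T_{00}\,dx}\longrightarrow\frac{\int_B\beta_B(x,e)\,v^2\,dx}{\int v^2\,dx}\,.
\end{equation}
So $\beta_B(x,e)$ is the local inverse temperature of \cite{ABCH}. Comparing \eqref{beam} with \eqref{ball}, and rescaling, we find that the ball of radius $R$ centred at the origin has
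\begin{equation}\label{bR}
\beta(x,p)=\pi|p|\,\frac{R^2-|x|^2}R\,,\qquad|x|<R\,.
\end{equation}

\begin{proposition}\label{bounds}
Let $x\in B$ and $|e|=1$. Let $\ell$ be the width of $B$ in the direction $e$, and put $s=\sigma_B(e)-x\cdot e$.

$(a)$ $\pi\delta(x)\leq\beta_B(x,e)\leq2\pi\delta(x)$.

$(b)$ $\beta_B(x,e)\leq2\pi s\,(1-s/\ell)$.

$(c)$ If $\delta(x+\rho e)\geq\rho$ and $\delta(x-\rho e)\geq\rho$, then $\beta_B(x,e)\geq2\pi\rho$.
\end{proposition}
\begin{proof}
$(a)$ Use \eqref{bR} for the largest ball centred at $x$ and contained in $B$, and use \eqref{wedge}.

$(b)$ Translate $B$ so that its projection on $e$ is $(-\ell/2,\ell/2)$. Let $F\in\E(B)$ peak at $(x,re)$, and put
\[
\tilde F(\tau,p)=F(\tau,\tau e)\,\varrho(\tau-r,p-re)\,.
\]
Here $\varrho$ is the transform of an even, non-negative bump function with integral $1$ and very small support. The source of the first factor lies on a compact part of the segment $|t|<\ell/2$ of the time axis. So $\tilde F$ is a competitor for the ball of radius $\ell/2$. It peaks at $((x\cdot e)e,re)$, and $\Gamma(\tilde F)\geq\Gamma(F)$. Now apply \eqref{bR}.

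$(c)$ We may take $x=0$. Let $\alpha>0$ and $R=\rho/\cosh\alpha$. By \eqref{bR}, for large $r$ the ball of radius $R$ has a competitor $F$ that peaks at $(0,re)$, with $\Gamma(F)=(\pi R-o(1))\,r$.

Let $\Lambda$ be the boost along $e$ that multiplies the null vector $(1,e)$ by $\exp\alpha$. It preserves both cones, and $F_+$ has a critical point at its peak. So $F\circ\Lambda$ peaks at $(0,r\exp(-\alpha)\,e)$, with the same value of $\Gamma$. Its source lies in the double cone with tips $\pm(\rho,-\rho\tanh\alpha\;e)$. By concavity, $\delta\geq\rho$ at the spatial projections of the tips, so this double cone is contained in $O_B$. Hence
\[
\beta_B(0,e)\geq\pi\rho\,\frac{\exp\alpha}{\cosh\alpha}\,,
\]
and we let $\alpha\to\infty$.
\end{proof}

These bounds already give exact values. Let $B$ be the cube $(-1,1)^d$, and let $x=(1-\rho)e_1$ with $0<\rho\leq1/2$. Then
\[
\beta_B(x,e_2)=2\pi\rho\,,\qquad\beta_B(x,e_1)=2\pi\rho-\pi\rho^2\,.
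\]
The first value follows from $(a)$ and $(c)$. The second follows from $(b)$ and from \eqref{bR} for the inscribed ball. So the temperature depends on the direction. This is the general rule.

\begin{theorem}\label{rigid}
The inverse temperature $\beta_B(x,e)$ is independent of the unit vector $e$, for every $x\in B$, if and only if $B$ is a ball.

In particular, if $B$ is not a ball, there is no continuous weight $b$ such that $S_B(\Phi)=\int_Bb\,T_{00}\,dx$ up to terms of lower order at high frequency.
\end{theorem}
\begin{proof}
The second statement follows from the first and \eqref{beam}. Balls are covered by \eqref{bR}. Suppose, conversely, that $\beta_B(x,e)=b(x)$ on $B$, and let $D$ be the diameter of $B$.

Apply Proposition \ref{bounds}$(b)$ in the direction from $x$ to a nearest boundary point. It gives $b(x)\leq2\pi(\delta(x)-\delta(x)^2/D)$. Combining this with $(c)$, we obtain, for every unit vector $e$,
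\begin{equation}\label{chord}
\delta(x\pm\rho e)\geq\rho\quad\Longrightarrow\quad\delta(x)\geq\rho+\rho^2/D\,.
\end{equation}

Let $y_1,y_2\in\partial B$ be at distance $D$. If $B$ contains the open ball with diameter $[y_1,y_2]$, then it is equal to this ball. Otherwise, that ball contains a point $y\notin\bar B$ off the line $y_1y_2$. The circular arc from $y_1$ to $y_2$ through $y$ is then shorter than a half circle and has radius $R>D/2$. Both properties persist if we move $y_1$ and $y_2$ slightly into $B$, and we do so.

For small $\rho$, the segment $[y_1,y_2]$ lies in $\{\delta>\rho\}$. Bend it continuously to the above arc, through circular arcs with the same end points. All of these have radius at least $R$. There is a first arc that contains a point $y_*$ with $\delta(y_*)=\rho$, and this arc lies in $\{\delta\geq\rho\}$. Since $\delta$ is $1$-Lipschitz, the distance from $y_*$ to the end points is bounded below independently of $\rho$.

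Take the chord of this arc that has length $2\rho$ and is parallel to the tangent at $y_*$. Its midpoint $x$ is within distance $\rho^2/2R+O(\rho^4)$ of $y_*$. Thus
\[
\delta(x)\leq\rho+\rho^2/2R+O(\rho^4)\,.
\]
For small $\rho$ this contradicts \eqref{chord}, because $2R>D$.
\end{proof}

\section{Concentration in convex sets}\label{slepian}
We finally return to signal transmission. Let $\Sigma\subset\RR^d$ be a second bounded open convex set. Let $T_h$ be the concentration operator on $L^2(B)$, defined by
\[
(f,T_hf)=\int_{\Sigma/h}|\hat f|^2\,dp\,,
\]
and let $\lambda_1(h)\geq\lambda_2(h)\geq\cdots$ be its eigenvalues. For intervals, the exponential behaviour of $1-\lambda_k$ was found by Slepian \cite{Sl} by means of the prolate operator. See \cite{KL} for recent estimates for more general sets.

Now let $F$ range over the Fourier transforms of functions in $C_0^\infty(B)$. We say that $F$ peaks at $(x,p)$ if $|F|$ takes a non-zero maximum over $\RR^d$ at $p$ and $\nabla\log F(p)=-ix$. For $(x,\xi)\in B\times\Sigma$, put
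\[
\beta_{B,\Sigma}(x,\xi)=\sup\Big\{\frac2r\log\frac{\max|F|}{\max_{\RR^d\setminus r\Sigma}|F|}\ :\ r>0\,,\ F\text{ peaks at }(x,r\xi)\Big\}\,.
\]
This function is non-negative. It is at most $2\,{\rm diam}\,B\cdot{\rm diam}\,\Sigma$, by the Phragm\'en--Lindel\"of theorem on a complex line through the peak, slit along the two real half-lines outside $r\Sigma$. Taking products, as in Proposition \ref{props}, shows that it is concave in $x$. It increases with $B$ and with $\Sigma$, and
\[
\beta_{B,\lambda\Sigma+\eta}(x,\lambda\xi+\eta)=\lambda\,\beta_{B,\Sigma}(x,\xi)\,.
\]
Hence it is continuous on $B\times\Sigma$, and $\beta_{B_\e,\Sigma_\e}\to\beta_{B,\Sigma}$ there.

\begin{theorem}
For all but countably many $E>0$,
\[
\lim_{h\to0}\,(2\pi h)^d\,\#\big\{k:1-\lambda_k(h)\leq e^{-E/h}\big\}={\rm vol}\,\{\beta_{B,\Sigma}>E\}\,.
\]
\end{theorem}
\begin{proof}
We work in momentum space, and extend $T_h$ by zero to $L^2(\RR^d)$. Let $\Pi$ be the projection onto the eigenfunctions being counted. Put $[F]_+=F$, and let $[F]_-$ be the restriction of $F$ to the complement of $\Sigma/h$. Then $\|[F]_-\|^2=(F,(1-T_h)F)$. So Lemma \ref{conc} holds for $\Pi$, with $E/h$ in place of $E$.

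The proofs of Propositions \ref{lower} and \ref{upper} now apply at every $z_0\in B\times\Sigma$, with the group of translations of $p$ in place of $\G$. Lemma \ref{mass} and the factor $\tau^d$ are not needed, and there are two further changes.

In Proposition \ref{lower}, moving the peak translates the argument of the fixed function $F$ by a small amount. This changes its maximum outside $r\Sigma$ by a small amount, which the strict inequality $\Gamma>rE$ absorbs.

In Proposition \ref{upper}, the average $V$ is the convolution of $U$ with a bump function of width $h^{-1/2}$. So the first bound in \eqref{Z} holds outside $\Sigma_\e/h$. We obtain $\beta_{B_{2\e},\Sigma_\e}(z_0)\geq E$, and let $\e\to0$.

Thus, on $B\times\Sigma$, the quantity $\|\Pi\psi_z\|^2$ tends to $1$ where $\beta_{B,\Sigma}>E$ and to $0$ where $\beta_{B,\Sigma}<E$. By \eqref{res},
\[
(2\pi h)^d\,{\rm Tr}\,\Pi=\int\|\Pi\psi_z\|^2\,dz\,.
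\]
It remains to discard the complement of $B\times\Sigma$. For small $h$ we have $\Pi\leq2T_h$. The integral of $(\psi_z,T_h\psi_z)$ over all $z$ equals $(2\pi h)^d\,{\rm Tr}\,T_h=|B||\Sigma|$, and the integrand tends to $1$ on $B\times\Sigma$. So its integral over the complement tends to $0$. The theorem follows for every $E$ such that $\{\beta_{B,\Sigma}=E\}$ has measure zero.
\end{proof}

The modular energy of a wave and the logarithmic concentration of a signal are thus governed by the same extremal problem. For the wave, the two halves of the light cone play the roles of the pass band and the stop band.

\end{document}
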